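\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\B}{\mathbb{B}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{center} {\bf THE MEMBERSHIP PROBLEM IN FREE BURNSIDE GROUPS} \end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.8cm}

\begin{center} {\small ABSTRACT: Using aperiodic labelings of graphs, we show that for every sufficiently large odd $n$ the recursively enumerable subgroups of the free Burnside group $\B(m,n)$ are exactly its intersections with the finitely generated subgroups of $\B(m+2,n)$. It follows that $\B(2,n)$ has a finitely generated subgroup with undecidable membership problem and does not have the Howson property.} \end{center}

\vspace{1cm}

In 1968 P.~Novikov and S.~Adian proved that the free Burnside group $\B(m,n)$ is infinite for $m\geq 2$ and large odd $n$. Their theory also solves the word problem and the conjugacy problem in this group; see [Ad], where $n\geq 665$. The next classical algorithmic question is the membership (or occurrence) problem for finitely generated subgroups.

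\medskip

In a free group this problem is decidable, and the intersection of two finitely generated subgroups is finitely generated. The second statement is known as the Howson property [Ho]. Both follow from the description of subgroups by finite labeled graphs [St]. The membership problem is undecidable in $\mathbb{F}_2\times \mathbb{F}_2$ by a theorem of K.~Mihailova [Mi], and in free solvable groups of derived length at least three by a theorem of U.~Umirbaev [Um].

\medskip

For free Burnside groups, to our knowledge, both the membership problem and the Howson property have remained open. The closest result is due to O.~Kharlampovich [Kh]. For large composite exponents, she constructed a group which is finitely presented in the Burnside variety and has undecidable word problem. R.~Coulon and D.~Gruber [CG] obtained further undecidability results and a Rips construction in Burnside varieties. These works concern quotients of $\B(m,n)$. In $\B(m,n)$ itself they provide {\em normal closures} of finite sets, rather than finitely generated subgroups. We answer both questions for all large odd exponents, prime ones included, by proving the following.

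\bigskip

{\bf Theorem.} {\em There exists $n_0$ such that for every odd $n\geq n_0$, every $m\geq 1$ and every subgroup $X\leq \B(m,n)$ the following are equivalent:}

(i) {\em $X$ is recursively enumerable;}

(ii) {\em $X = H\cap \B(m,n)$ for some finitely generated subgroup $H\leq \B(m+2,n)$.}

\bigskip

This parallels G.~Higman's description of the benign subgroups of a free group [Hi]. Higman needs a specially designed finitely presented group to contain $H$, whereas here the ambient group has no relations besides the law $x^n=1$. We deduce that $\B(2,n)$ has undecidable membership problem, fails the Howson property, and contains a finitely generated subgroup with undecidable conjugacy problem. We also show that no algorithm can tell whether a finite set generates $\B(4,n)$.

\medskip

{\bf Aperiodic labelings.} Our starting point is the idea of A.~Akhmedov [Ak]. He proves that $\B(m,n)$ is non-amenable by building trees all of whose paths carry aperiodic words, so that the Burnside relations cannot identify their vertices. (A related argument is used in [CST] for exponents $n\geq 557$.) We use such trees to store the configurations of a Turing machine. We also extend the idea to graphs in which some periodic paths are planted on purpose, as cycles of length $n$. Along each planted cycle the law $x^n=1$ performs one step of a computation, and finitely many cycles perform infinitely many steps. Aperiodicity elsewhere ensures that the law does nothing more. The proof of the Theorem uses only one fact from the theory of Burnside groups, a criterion of R.~Coulon [Co] which is stated in Section 1.

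\bigskip

{\bf Definition of the membership problem.} Let $G$ be a group with a fixed finite generating set.

\medskip

{\em Definition 0.} A subgroup $X\leq G$ is {\em recursively enumerable} if the set of words representing elements of $X$ is recursively enumerable. It has {\em decidable membership problem} if this set is recursive.

\vspace{1cm}

\begin{center} STRUCTURE OF THE PAPER \end{center}

\bigskip

Section 1 introduces a property $(C)$ of labeled graphs and shows that the Burnside relations do not identify vertices of a graph with this property.

Section 2 treats subgroups defined by finite systems of inclusions. We first allow only intersections and conjugations, and then arbitrary endomorphisms.

Section 3 describes every recursively enumerable subgroup by such a system, and completes the proof of the Theorem.

Section 4 contains the applications.

\vspace{1cm}

\begin{center} SOME NOTATIONS. \end{center}

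\bigskip

{\bf 1.} Alphabets are finite or countable. A {\em word over $A$} is a finite sequence of letters from $A\cup A^{-1}$, not necessarily reduced. It is {\em positive} if it has no letter from $A^{-1}$. The empty word is denoted by $1$, and $\equiv$ is letter-by-letter equality.

\medskip

{\bf 2.} $\B(A)$ is the free Burnside group of exponent $n$ with basis $A$, and $\B(m,n)=\B(\{x_1,\ldots ,x_m\})$. If $A\subseteq A'$, then $\B(A)$ is a retract of $\B(A')$, and we regard it as a subgroup. A word and the element it represents are denoted by the same symbol.

\medskip

{\bf 3.} An {\em $A$-graph} is a set $\Gamma$ of vertices with a partially defined injective map $x\mapsto x\cdot a$ for each $a\in A$. The letter $a^{-1}$ acts by the inverse map. For a word $w$, the vertex $x\cdot w$ is obtained by applying the letters of $w$ from left to right, and it is defined only if every step is defined. If $x\cdot w$ is defined, then freely reducing $w$ does not change it. If $x\cdot w=y\cdot w$, then $x=y$. We call $w$ a {\em loop at $x$} if $x\cdot w=x$.

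\medskip

{\bf 4.} The {\em Schreier graph} of $X\leq \B(A)$ is the set of cosets $Xg$, with $Xg\cdot a=Xga$. Its base vertex is the coset $X$.

\medskip

{\bf 5.} A word is {\em cube-free} if it has no subword $vvv$ with $v$ non-empty. The {\em Thue--Morse word} $01101001\ldots$ is obtained from $0$ by iterating the substitution $0\mapsto 01,\ 1\mapsto 10$. It is cube-free ([Lo], Chapter 2).

\medskip

{\bf 6.} An {\em aperiodic tree} over $\Sigma$ is a non-empty set $T$ of positive cube-free words over $\Sigma$ which is closed under taking prefixes. It is a $\Sigma$-graph, with $W\cdot a=Wa$ whenever $Wa\in T$. The {\em Thue--Morse ray} over a two-letter alphabet is the aperiodic tree formed by the prefixes of the Thue--Morse word.

\vspace{1cm}

{\bf 1. Property $(C)$ and aperiodic trees.}

\bigskip

We use the main theorem of [Co], for three generators only.

\medskip

{\bf Coulon's criterion.} {\em There exist constants $n_1$ and $\xi$ such that the following holds for every odd $n\geq n_1$. A reduced word is trivial in $\B(3,n)$ if and only if it can be brought to the empty word by finitely many moves, where a move replaces a reduced word $pu^{\ell}s$, with $\ell>n/2-\xi$, by the reduced form of $pu^{\ell-n}s$.}

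\medskip

We put $n_0=\max\{n_1,6\xi,665\}$ and fix an odd $n\geq n_0$ for the rest of the paper. Thus $\ell>n/3$ in every move.

\medskip

{\em Definition 1.} An $A$-graph has {\em property $(C)$} if for every vertex $x$ and every word $u$ over $A$,
$$x\cdot u^{\ell}\ \text{ is defined for some } \ell>n/3 \quad \Longrightarrow \quad x\cdot u^n=x .$$

A condition of the same kind is part of the graphical small cancellation hypothesis in [CG]. We impose no small cancellation. Every Schreier graph of a subgroup of $\B(A)$ has property $(C)$. By the next lemma, which is a version of Lemma 1 of [Ak], so does every aperiodic tree.

\bigskip

{\bf Lemma 1.} Let $T$ be an aperiodic tree, $W\in T$, and let $v$ be a word such that $W\cdot v^3$ is defined. Then $W\cdot v=W$.

\medskip

PROOF: It suffices to show that $v$ is freely trivial. Suppose it is not. Then the reduced form of $v^3$ contains a subword $ccc$ with $c$ non-empty. Put $W'=W\cdot v^3\in T$. In the free group $v^3=W^{-1}W'$, so this reduced form is $P^{-1}P'$, where $P$ and $P'$ are suffixes of $W$ and $W'$. In $P^{-1}P'$ no positive letter precedes a negative one, so all letters of $c$ have the same sign. Hence $ccc$ lies in $P^{-1}$ or in $P'$. This is impossible, since $W$ and $W'$ are cube-free. $\square$

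\bigskip

{\em Definition 2.} Let $T$ be an aperiodic tree over $\Sigma$, and let $Q$ be an alphabet disjoint from $\Sigma$. Regard $T\times Q$ as an alphabet, and let $\Gamma$ be a $(T\times Q)$-graph. The $(\Sigma\cup Q)$-graph $\Gamma^T$ has vertex set $\Gamma\times T$, and
$$(x,W)\cdot a=(x,\,W\cdot a), \qquad (x,W)\cdot q=(x\cdot (W,q),\,W) \qquad (a\in\Sigma,\ q\in Q)$$
whenever the right sides are defined. For a word $w$ over $T\times Q$, let $\widehat w$ be the result of substituting $WqW^{-1}$ for each letter $(W,q)$.

\medskip

Whenever $x\cdot w$ is defined, we have
$$(x,1)\cdot \widehat w=(x\cdot w,\,1). \eqno (1)$$

\medskip

{\bf Lemma 2.} If $\Gamma$ has property $(C)$, then so does $\Gamma^T$.

\medskip

PROOF: Suppose $(x,W)\cdot u^{\ell}$ is defined, with $\ell>n/3$. Let $v$ be the word $u$ with the letters from $Q^{\pm1}$ deleted. Then $W\cdot v^3$ is defined, so $W\cdot v=W$ by Lemma 1.

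Read $u$ from $(x,W)$. Replace each letter $q^{\pm1}$ by $(W',q)^{\pm1}$, where $W'$ is the second coordinate at that moment, and delete the letters from $\Sigma^{\pm1}$. Call the resulting word $u_*$. For every $y\in\Gamma$ we have $(y,W)\cdot u=(y\cdot u_*,W)$, and one side is defined exactly when the other is. So $x\cdot u_*^{\ell}$ is defined. Hence $x\cdot u_*^n=x$, and $(x,W)\cdot u^n=(x,W)$. $\square$

\bigskip

{\bf Proposition 1.} Let $\Gamma$ be an $A$-graph with property $(C)$, and suppose that $x\cdot w$ is defined.

(i) If $w=1$ in $\B(A)$, then $x\cdot w=x$.

(ii) If $w$ belongs to a subgroup of $\B(A)$ generated by loops at $x$, then $x\cdot w=x$.

\medskip

PROOF: (i) Assume first that $|A|=3$. We may take $w$ reduced. Consider a move applied to a word $pu^{\ell}s$ for which $x\cdot pu^{\ell}s$ is defined, and put $y=x\cdot p$. By $(C)$ we have $y\cdot u^n=y$. Therefore $y\cdot u^j$ is defined for all $j\in\Z$, and $y\cdot u^{\ell-n}=y\cdot u^{\ell}$. So the new word can also be read from $x$, and it leads to the same vertex. By Coulon's criterion we reach the empty word after finitely many moves. Thus $x\cdot w=x$.

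For an arbitrary $A$, let $T$ be the Thue--Morse ray over $\{a,b\}$ and let $Q=\{q\}$. Identify $A$ with a subset of $T\times Q$. If the remaining letters are nowhere defined, then $\Gamma$ becomes a $(T\times Q)$-graph with property $(C)$. By Lemma 2, $\Gamma^T$ is an $\{a,b,q\}$-graph with property $(C)$. The word $\widehat w$ is trivial in $\B(\{a,b,q\})$, so the first case and $(1)$ give $x\cdot w=x$.

(ii) There is a loop $h$ at $x$ with $h^{-1}w=1$ in $\B(A)$. Apply (i) to $h^{-1}w$. $\square$

\bigskip

{\bf Corollary 1.} For $T$, $\Sigma$, $Q$ as in Definition 2, the homomorphism $\B(T\times Q)\to \B(\Sigma\cup Q)$ sending $(W,q)$ to $WqW^{-1}$ is injective.

\medskip

PROOF: Let $\Gamma$ be the Schreier graph of the trivial subgroup of $\B(T\times Q)$, with base vertex $o$. By Lemma 2, $\Gamma^T$ has property $(C)$. If $\widehat w=1$, then Proposition 1 and $(1)$ give $o\cdot w=o$, that is, $w=1$. $\square$

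\bigskip

{\bf Remark 1.} Free Burnside subgroups of infinite rank were first found by V.~Shirvanyan [Sh], and aperiodic words are used to construct such subgroups in [OS]. We need the particular bases of Corollary 1 because they behave well under substitutions. Note also that $n_0$ does not depend on $A$ in Proposition 1. This matters, since the alphabets in the next section grow with $n$.

\vspace{1cm}

{\bf 2. Systems of inclusions.}

\bigskip

{\em Definition 3.} Let $A$ be finite. Adapting Higman's term, we call a subgroup $X\leq \B(A)$ {\em freely benign} if $X=H\cap \B(A)$ for some finite alphabet $A'\supseteq A$ and some finitely generated subgroup $H\leq \B(A')$.

\medskip

{\em Definition 4.} A {\em system} over a group $G$ is a finite list of conditions on unknown subgroups $X_1,\ldots ,X_r$ of $G$, each of one of the forms

\smallskip

$(S_1)$ \quad $g\in X_k$,

$(S_2)$ \quad $g^{-1}(X_i\cap X_j)\,g\leq X_k$,

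$(S_3)$ \quad $\varphi(X_i)\leq X_k$,

\smallskip

\noindent where $g$ is a given element and $\varphi$ is a given endomorphism of $G$. The indices need not be distinct, so $(S_2)$ includes the condition $X_i\leq X_k$. A system is {\em inner} if it has no conditions of the form $(S_3)$.

\medskip

The tuple $(G,\ldots ,G)$ is a solution, and the componentwise intersection of any family of solutions is a solution. So every system has a {\em least solution}. We will show that over $\B(A)$ its components are freely benign.

\bigskip

{\bf Lemma 3.} Let a group satisfying the law $x^n=1$ act on a set from the right. Let $s,w$ be elements of the group, and let $y_t$ $(t\in\Z/n)$ be points with $y_ts=y_{t+1}$ for all $t$. If $w$ fixes $y_t$ for all $t\neq 0$, then $w$ fixes $y_0$.

\medskip

PROOF: For $t\neq 0$ we have $y_tws=y_{t+1}$. Hence $y_1(ws)^{n-1}=y_0$, and $y_0ws=y_1(ws)^n=y_1=y_0s$. $\square$

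\bigskip

A similar use of the relation $(ws)^n=1$, in which one edge of a cycle is recovered from the others, appears in the work on the first $\ell^2$-Betti number and the cost of Burnside groups [FK], [DS].

\bigskip

{\bf Lemma 4.} There is a partition $(\Z/n)\setminus\{0\}=I\sqcup J$ such that every arithmetic progression in $\Z/n$ consisting of at least $n/4$ distinct terms meets both $I$ and $J$.

\medskip

PROOF: It is enough to consider progressions of exactly $L=\lceil n/4\rceil$ distinct terms, and there are at most $n^2$ of them. For a uniformly random partition, each of them misses $I$ or $J$ with probability at most $2^{2-L}$. Since $n\geq 665$, we have $n^22^{2-L}<1$. $\square$

\bigskip

{\bf Proposition 2.} Let $A$ be finite, and let $(X_1,\ldots ,X_r)$ be the least solution of an inner system over $\B(A)$. Then every $X_i$ is freely benign.

\medskip

PROOF: It suffices to treat $X_1$. We fix a word over $A$ for each element $g$ occurring in the system.

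\medskip

{\em Step 1. The graph.} Let $R$ be the set of conditions of the form $(S_2)$, and let $V$ be the vector space over $\Z/3$ with basis $e_{\rho,t}$ $(\rho\in R,\ t\in\Z/n)$. A pair $\beta=(\rho,v)\in R\times V$ is called a {\em block}, and the $n$ vectors $v+e_{\rho,t}$ are the vectors of this block.

Two different blocks have at most one common vector. Indeed, if $(\rho,v)$ and $(\rho',v')$ have two common vectors, then
$$v+e_{\rho,t}=v'+e_{\rho',\tau}, \qquad v+e_{\rho,t'}=v'+e_{\rho',\tau'}, \qquad t\neq t' .$$
So $e_{\rho,t}-e_{\rho,t'}=e_{\rho',\tau}-e_{\rho',\tau'}$. As $1\neq -1$ in $\Z/3$, we get $(\rho,t)=(\rho',\tau)$, and then $v=v'$.

For $1\leq i\leq r$ and $v\in V$, let $Y_{i,v}$ be a copy of the Schreier graph of $X_i$, with base vertex $o_{i,v}$. We say that its vertices lie {\em over $v$}. Let $\Gamma$ be the disjoint union of these graphs, and put $o=o_{1,0}$. We enlarge $A$ to a finite alphabet $A'$ by adding two kinds of letters.

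First, for $(i,v)\neq(1,0)$ we add a letter $c_{i,v}$. It is defined only at $o$, and $o\cdot c_{i,v}=o_{i,v}$. We let $c_{1,0}$ be the empty word.

Second, let $\beta=(\rho,v)$ be a block, where $\rho$ is the condition $g^{-1}(X_i\cap X_j)g\leq X_k$. With $I,J$ from Lemma 4, put
$$p_{\beta,t}=\begin{cases} c_{i,\,v+e_{\rho,t}} & \text{if } t\in I,\\ c_{j,\,v+e_{\rho,t}} & \text{if } t\in J,\\ c_{k,\,v+e_{\rho,0}}\;g^{-1} & \text{if } t=0,\end{cases} \qquad\qquad y_{\beta,t}=o\cdot p_{\beta,t}.$$
The vertex $y_{\beta,t}$ lies over $v+e_{\rho,t}$, so these $n$ vertices lie over different vectors. We add a letter $s_\beta$ which is defined only at them, by $y_{\beta,t}\cdot s_\beta=y_{\beta,t+1}$. Now $\Gamma$ is an $A'$-graph.

The stabilizer of $y_{\beta,t}$ in $\B(A)$ is $X_i$ for $t\in I$, it is $X_j$ for $t\in J$, and it is $gX_kg^{-1}$ for $t=0$. Since the condition $\rho$ holds, we obtain:

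\medskip

$(*)$ \ if a word over $A$ fixes $y_{\beta,t}$ for some $t\in I$ and for some $t\in J$, then it fixes $y_{\beta,t}$ for all $t$.

\medskip

{\em Step 2. $\Gamma$ has property $(C)$.} Suppose that $x\cdot u^{\ell}$ is defined, with $\ell>n/3$.

Call a word {\em rigid} if it can be read from at most one vertex. If $u\equiv u_1u_2u_3$ with $u_2$ rigid, then $x\cdot u_1=(x\cdot u)\cdot u_1$. Hence $x\cdot u=x$, and we are done.

Every letter $c_{i,v}^{\pm1}$ is rigid. So is every word $s_\beta^{\pm1}ws_{\beta'}^{\pm1}$ with $\beta\neq\beta'$ and $w$ a word over $A$. Indeed, $w$ must lead from a vertex $y_{\beta,t}$ to a vertex $y_{\beta',\tau}$ over the same vector. This vector is common to $\beta$ and $\beta'$, which determines $t$.

If $u$ is a word over $A$, then $x\cdot u^n=x$, because $x$ lies in a Schreier graph. There remains the case
$$u\equiv w_0\,s^{\epsilon_1}w_1\ldots s^{\epsilon_{b-1}}w_{b-1}\,s^{\epsilon_b}w',\qquad b\geq 1,\quad \epsilon_a=\pm1,$$
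where $s=s_\beta$ for a single block $\beta$, and $w_0,\ldots ,w_{b-1},w'$ are words over $A$. Put $w_b\equiv w'w_0$ and $u'\equiv s^{\epsilon_1}w_1\ldots s^{\epsilon_b}w_b$, so that $uw_0\equiv w_0u'$. Write $y_t=y_{\beta,t}$, $\delta_a=\epsilon_1+\ldots+\epsilon_a$ and $d=\delta_b$.

The word $w_0(u')^{\ell-1}s^{\epsilon_1}$ is a prefix of $u^{\ell}$, so it can be read from $x$. In particular $x\cdot w_0=y_t$ for some $t$. In this prefix, each of the segments $w_a$ with $a\geq1$ stands between two letters $s^{\pm1}$. So it begins and ends at vertices of the cycle $(y_\tau)$. These two vertices lie over the same vector, and therefore coincide. Thus, for $1\leq a\leq b$,
$$w_a\ \text{ fixes }\ y_{t+\delta_a+\nu d}\qquad\text{for } \nu=0,1,\ldots ,\ell-2. \eqno (2)$$

We claim that $(2)$ holds for all $\nu\in\Z$. If the $\ell-1$ residues in $(2)$ are not distinct, then they already exhaust $t+\delta_a+\Z d$. If they are distinct, then they meet both $I$ and $J$ by Lemma 4, since $\ell-1\geq n/4$. In this case $(*)$ proves the claim.

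Consequently $y_t\cdot (u')^n=y_{t+nd}=y_t$. Since $u^nw_0\equiv w_0(u')^n$, this says that $x\cdot u^nw_0=x\cdot w_0$. Hence $x\cdot u^n=x$.

\medskip

{\em Step 3. The subgroup.} Let $H\leq \B(A')$ be generated by the following finite set of words:

\smallskip

(a) \ $c_{k,v}\,g\,c_{k,v}^{-1}$, for every condition $g\in X_k$ of the system and every $v\in V$;

(b) \ $p_{\beta,t}\,s_\beta\,p_{\beta,t+1}^{-1}$, for every block $\beta$ and every $t\in\Z/n$.

\smallskip

All these words are loops at $o$. Let $w$ be a word over $A$ with $w\in H$. Then $o\cdot w$ is defined, and $o\cdot w=o$ by Step 2 and Proposition 1. So $w\in X_1$, and we have proved that $H\cap\B(A)\leq X_1$.

For the opposite inclusion, consider the subgroups
$$Z_i=\{w\in\B(A)\ |\ c_{i,v}\,w\,c_{i,v}^{-1}\in H\ \text{ for all } v\in V\}.$$
They satisfy the conditions $(S_1)$ because of the generators (a). Let $\rho$ be the condition $g^{-1}(X_i\cap X_j)g\leq X_k$, let $w\in Z_i\cap Z_j$, and let $\beta=(\rho,v)$. The group $\B(A')$ acts on the right cosets of $H$. Because of the generators (b), $s_\beta$ sends $Hp_{\beta,t}$ to $Hp_{\beta,t+1}$. The element $w$ fixes $Hp_{\beta,t}$ for all $t\neq0$. By Lemma 3 it fixes $Hp_{\beta,0}$, which means that
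$$c_{k,\,v+e_{\rho,0}}\;(g^{-1}wg)\;c_{k,\,v+e_{\rho,0}}^{-1}\in H .$$
As $v\in V$ is arbitrary, $g^{-1}wg\in Z_k$. Thus $(Z_1,\ldots ,Z_r)$ is a solution of the system, and $X_1\leq Z_1$ by minimality. Finally $Z_1\leq H$, since $c_{1,0}$ is empty. $\square$

\bigskip

{\bf Remark 2.} The normal closure of $g_1,\ldots ,g_k$ in $\B(A)$ is the least solution of the inner system $g_1,\ldots ,g_k\in X$, \ $a^{-1}Xa\leq X$ $(a\in A^{\pm1})$. So it is freely benign. Together with [Kh], this already gives undecidable membership for large odd composite exponents. The arguments below do not use [Kh].

\bigskip

We now remove the restriction to inner systems. The device is a fibre product, as in [Mi].

\medskip

{\bf Proposition 3.} Let $A$ be finite, and let $(X_1,\ldots ,X_r)$ be the least solution of an arbitrary system over $K=\B(A)$. Then every $X_i$ is freely benign.

\medskip

PROOF: We first write an inner system over $K\times K$, whose unknowns include $X_1',\ldots ,X_r'$. Finitely generated subgroups may be used as constants on the left sides of conditions: for each of them we add an unknown which is required to contain its generators. We use the constants
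$$K\times 1,\qquad 1\times K,\qquad \Delta=\{(x,x)\ |\ x\in K\},\qquad \Delta_\varphi=\{(x,\varphi(x))\ |\ x\in K\}.$$

The conditions $(S_1)$ and $(S_2)$ are copied, with $X_i'$ in place of $X_i$ and $(g,1)$ in place of $g$. For each condition $\varphi(X_i)\leq X_k$ we take three new unknowns $M_1,M_2,M_3$ and require
$$\begin{array}{ll} X_i'\leq M_1, & 1\times K\leq M_1,\\ M_1\cap\Delta_\varphi\leq M_2, & K\times 1\leq M_2,\\ M_2\cap\Delta\leq M_3, & 1\times K\leq M_3,\\ M_3\cap (K\times 1)\leq X_k'. & \end{array}$$
One solution of the new system is
$$X_i'=X_i\times1,\quad M_1=X_i\times K,\quad M_2=K\times\varphi(X_i),\quad M_3=\varphi(X_i)\times K .$$
In any solution, $(x,1)\in X_i'$ implies successively that $(x,\varphi(x))\in M_2$, that $(\varphi(x),\varphi(x))\in M_3$, and that $(\varphi(x),1)\in X_k'$. So the subgroups $\{x\in K\ |\ (x,1)\in X_i'\}$ solve the original system, and they contain the $X_i$. Hence $X_i'=X_i\times1$ in the least solution.

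Next, let $\bar A=\{\bar a\ |\ a\in A\}$ be a disjoint copy of $A$. Define $\eta:\B(A\cup\bar A)\to K\times K$ by $a\mapsto(a,1)$, $\bar a\mapsto(1,a)$. This map is onto, and its kernel is the normal closure of the finitely many commutators $[a,\bar b]$, $a,b\in A$. Lift the elements occurring in the inner system to $\B(A\cup\bar A)$. Add an unknown $N$ with the conditions of Remark 2 for these commutators, and require that $N$ be contained in all the other unknowns.

In every solution of the lifted system all subgroups contain $\ker\eta$, so their images solve the system over $K\times K$. Conversely, the preimages of a solution over $K\times K$, together with $N=\ker\eta$, solve the lifted system. Therefore $\eta^{-1}(X_i\times1)$ is a component of the least solution of an inner system. It is freely benign by Proposition 2, and its intersection with $\B(A)$ is $X_i$. $\square$

\vspace{1cm}

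{\bf 3. Recursively enumerable subgroups.}

\bigskip

We use Turing machines in the form given to them by E.~Post ([Po]; see also [Ro], Chapter 12). Given a tape alphabet $\Lambda$ and a disjoint set of states $Q$, a {\em configuration} is a word $UqU'$, where $q\in Q$ and $U,U'$ are positive words over $\Lambda$, possibly empty. A set of relations $C=C'$ between configurations defines an equivalence $\sim$ on configurations, generated by $UCU'\sim UC'U'$.

\medskip

{\bf Post's theorem.} {\em Let $E$ be a recursively enumerable set of non-empty positive words in $a_1,\ldots ,a_m$. There exist finite sets $\Lambda\supseteq\{a_1,\ldots ,a_m,h\}$ and $Q\supseteq\{q_0,q_1\}$, and finitely many relations between configurations, such that a non-empty positive word $P$ in $a_1,\ldots ,a_m$ belongs to $E$ if and only if $hq_1Ph\sim q_0$.}

\medskip

A configuration cannot be written directly in a Burnside group, because the tape may contain $n$-th powers. We place it in an aperiodic tree instead.

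\medskip

{\em Definition 5.} Let $\Sigma=\{0,1\}\times(\Lambda\sqcup\{*\})$. For $\lambda\in\Lambda$, let $\theta_\lambda$ be the substitution
$$(\tau,\alpha)\ \mapsto\ (\tau,\alpha)\,(1-\tau,\lambda).$$
The {\em code} $[P]$ of a positive word $P$ over $\Lambda$ is defined by $[1]=(0,*)$ and $[P\lambda]=\theta_\lambda([P])$.

\bigskip

{\bf Lemma 5.} The words $[P]$ are cube-free and pairwise distinct.

\medskip

PROOF: The first coordinates of the letters of $[P]$ spell a prefix of the Thue--Morse word, so $[P]$ is cube-free. Only the empty word has a code of length one. The second letter of $[P\lambda]$ determines $\lambda$, and the letters in odd positions spell $[P]$. By induction, a word is determined by its code. $\square$

\bigskip

{\bf Proposition 4.} Every recursively enumerable subgroup $X\leq\B(m,n)$ is freely benign.

\medskip

PROOF: Call a positive word $P$ in $a_1,\ldots ,a_m$ an {\em input}, and let $\overline P\in\B(m,n)$ be the result of replacing each $a_i$ by $x_i$. Let $E$ be the set of non-empty inputs with $\overline P\in X$. This set is recursively enumerable. Since $x_i^{-1}=x_i^{n-1}$, every element of $X$ has the form $\overline P$ with $P\in E$. Apply Post's theorem to $E$.

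Take three disjoint copies $\Sigma_0,\Sigma_1,\Sigma_2$ of $\Sigma$ and one more letter $z$, and put
$$K=\B\big(\{x_1,\ldots ,x_m,z\}\sqcup\Sigma_0\sqcup\Sigma_1\sqcup\Sigma_2\sqcup Q\big).$$
Let $[P]_e$ be the code of $P$ written over $\Sigma_e$. For a positive word $P$ over $\Lambda$ and a configuration $C=UqU'$, define
$$\gamma(P,C)=WqW^{-1},\qquad W\equiv [P]_0\,[\widetilde U]_1\,[U']_2,$$
where $\widetilde U$ is $U$ written backwards.

The words $W$ are cube-free, being concatenations of three cube-free words over disjoint alphabets. So their prefixes form an aperiodic tree. By Lemma 5, different pairs $(P,C)$ give different pairs $(W,q)$. By Corollary 1, the subgroup $\Phi\leq K$ generated by all $\gamma(P,C)$ is a free Burnside group of exponent $n$ with these elements as a basis.

Let $\theta_{e,\lambda}$ be the endomorphism of $K$ which acts as $\theta_\lambda$ on $\Sigma_e$ and fixes the other letters. Then $\theta_{0,\lambda}$, $\theta_{1,\lambda}$, $\theta_{2,\lambda}$ send $\gamma(P,C)$ to
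$$\gamma(P\lambda,C),\qquad \gamma(P,\lambda C),\qquad \gamma(P,C\lambda)$$
respectively. We also need the following endomorphisms of $K$, which fix the letters not mentioned:

\smallskip

$\sigma_i$ $(1\leq i\leq m)$ acts as $\theta_{a_i}$ on $\Sigma_0$ and on $\Sigma_2$, and sends $z$ to $x_iz$;

$\psi$ acts as $\theta_h$ on $\Sigma_2$, and sends $z$ to $1$;

$\kappa$ sends $x_1,\ldots ,x_m$ to $1$;

$\pi$ sends all letters other than $x_1,\ldots ,x_m$ to $1$.

\smallskip

Consider the following system over $K$:

\smallskip

1) $X_1$ contains $\gamma(1,C)^{-1}\gamma(1,C')$ for each of the relations $C=C'$, and $\theta_{e,\lambda}(X_1)\leq X_1$ for all $e,\lambda$;

2) $\gamma(1,q_0)\in X_2$, and $\theta_{0,\lambda}(X_2)\leq X_2$ for all $\lambda$;

3) $X_3$ contains $X_1$, $X_2$ and $x_1,\ldots ,x_m$;

4) $\gamma(1,hq_1)z\in X_4$, and $\sigma_i(X_4)\leq X_4$ for all $i$;

5) $\psi(X_4)\leq X_5$, \quad $X_3\cap X_5\leq X_6$, \quad $\pi(X_6)\leq X_7$.

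\smallskip

Its least solution is computed line by line:
$$\begin{array}{l} X_1=\langle\, \gamma(P,C)^{-1}\gamma(P,C')\ |\ P \text{ arbitrary},\ C\sim C'\,\rangle,\\[2pt]
X_2=\langle\, \gamma(P,q_0)\ |\ P \text{ arbitrary}\,\rangle,\\[2pt]
X_3=\langle\, X_1,X_2,x_1,\ldots ,x_m\,\rangle,\\[2pt]
X_4=\langle\, \gamma(P,hq_1P)\,\overline P\,z\ |\ P \text{ an input}\,\rangle,\\[2pt]
X_5=\langle\, \gamma(P,hq_1Ph)\,\overline P\ |\ P \text{ an input}\,\rangle,\\[2pt]
X_6=X_3\cap X_5,\qquad X_7=\pi(X_6).\end{array}$$
By Proposition 3, it remains to prove that $X_7=X$.

\medskip

Let $P\in E$. Then $hq_1Ph\sim q_0$, so $\gamma(P,hq_1Ph)\in\langle X_1,X_2\rangle$. Therefore $\gamma(P,hq_1Ph)\overline P$ lies in $X_3\cap X_5$, and its image under $\pi$ is $\overline P$. Thus $X\leq X_7$.

\medskip

Conversely, since $\Phi$ is free, there is a homomorphism $\chi:\Phi\to\B(m,n)$ with
$$\chi(\gamma(P,C))=\begin{cases}\overline P & \text{if } P \text{ is an input and } C\sim hq_1Ph,\\ 1 & \text{otherwise.}\end{cases}$$
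We have $\chi(X_1)=1$. If $\chi(\gamma(P,q_0))\neq1$, then $P\in E$, so $\chi(X_2)\leq X$. The map $\kappa$ sends $X_5$ into $\Phi$. The homomorphisms $\pi$ and $\chi\circ\kappa$ agree on the listed generators of $X_5$, hence on all of $X_5$. Finally, $\kappa(X_3)=\langle X_1,X_2\rangle$. So for $g\in X_3\cap X_5$ we obtain
$$\pi(g)=\chi(\kappa(g))\in\chi(\langle X_1,X_2\rangle)\leq X .$$
Thus $X_7\leq X$. $\square$

\bigskip

{\bf Proof of the Theorem:} Assume (ii). The words which are trivial in $\B(m+2,n)$ can be enumerated, and so can the products of the generators of $H$. Hence one can enumerate the words in $x_1,\ldots ,x_m$ which represent elements of $H$. This gives (i).

Assume (i). By Proposition 4, $X=H_0\cap\B(m,n)$, where $H_0\leq\B(A')$ is finitely generated and $A'\supseteq\{x_1,\ldots ,x_m\}$ is finite. Let $T$ be the Thue--Morse ray over $\{x_{m+1},x_{m+2}\}$. Define $\iota:\B(A')\to\B(m+2,n)$ by fixing $x_1,\ldots ,x_m$ and sending the other letters of $A'$ to elements $Wx_1W^{-1}$ with distinct non-empty $W\in T$. By Corollary 1, with $Q=\{x_1,\ldots ,x_m\}$, the map $\iota$ is injective. It is the identity on $\B(m,n)$, so $H=\iota(H_0)$ satisfies (ii). $\square$

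\vspace{1cm}

{\bf 4. Applications.}

\bigskip

We keep the assumption that $n$ is odd and $n\geq n_0$. Since $n\geq665$, three classical facts are available. The word problem in $\B(m,n)$ is decidable, and centralizers of non-trivial elements are cyclic ([Ad], Chapter VI). Every $\B(m,n)$ embeds in $\B(2,n)$ [Sh].

\bigskip

{\bf Membership and intersections.}

\medskip

{\bf Corollary 2.} For every $m\geq2$, the group $\B(m,n)$ has a finitely generated subgroup with undecidable membership problem. It also has two finitely generated subgroups whose intersection is not finitely generated.

\medskip

PROOF: Let $W_j$ be the prefix of length $j$ of the Thue--Morse word in the letters $x_1,x_2$, and put $g_j=W_jx_3W_j^{-1}$. By Corollary 1, the $g_j$ form a basis of a free Burnside subgroup of $\B(3,n)$. Choose a recursively enumerable non-recursive set $D\subseteq\mathbb{N}$, and let $X=\langle g_j\ |\ j\in D\rangle$. Then $X$ is recursively enumerable, and $g_j\in X$ if and only if $j\in D$. Moreover $X$ is not finitely generated, because it maps onto an infinite direct sum of copies of $\Z/n$.

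By the Theorem, $X=H\cap\B(3,n)$ for a finitely generated $H\leq\B(5,n)$. So membership in $H$ is undecidable, and the intersection of $H$ with $\B(3,n)$ is not finitely generated. Both properties are preserved by an embedding of $\B(5,n)$ into $\B(2,n)\leq\B(m,n)$. $\square$

\medskip

{\bf Remark 3.} The distortion of $H$ is not bounded by any recursive function. Otherwise the solution of the word problem would decide membership in $H$.

\bigskip

{\bf Conjugacy in subgroups.} The solvability of the conjugacy problem in $\B(m,n)$ does not pass to its finitely generated subgroups.

\medskip

{\bf Corollary 3.} $\B(2,n)$ has a finitely generated subgroup with undecidable conjugacy problem.

\medskip

PROOF: Let $X\leq\B(3,n)$ be as in the previous proof. Its preimage $X'$ under the retraction $\B(4,n)\to\B(3,n)$ killing $x_4$ is recursively enumerable. So $X'=H'\cap\B(4,n)$ for a finitely generated $H'\leq\B(6,n)$.

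For $g\in\B(3,n)$, both $x_4$ and $g^{-1}x_4g$ lie in $H'$. Expressions for them in the generators of $H'$ can be found by enumeration. The centralizer of $x_4$ in $\B(6,n)$ is $\langle x_4\rangle\leq H'$. Hence the two elements are conjugate in $H'$ if and only if $g\in H'$, that is, if and only if $g\in X$. This is undecidable. Finally, $H'$ embeds in $\B(2,n)$. $\square$

\bigskip

{\bf Generating sets.}

\medskip

{\bf Corollary 4.} Let $m\geq4$. There is no algorithm which decides whether a given finite set generates $\B(m,n)$, and none which decides whether it generates a subgroup of finite index.

\medskip

PROOF: Put $G=\B(m-2,n)$, $e=x_{m-1}$ and $f=x_m$. Let $H\leq G$ be finitely generated with undecidable membership problem. In particular, $H$ has infinite index in $G$. For a word $w$ in the generators of $G$, put
$$H_w=\langle\, H,\ \ ex_ie^{-1}\ (i\leq m-2),\ \ efe^{-1},\ \ wef\,\rangle .$$
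If $w\in H$, then $H_w$ contains $(efe^{-1})^{-1}(ef)=e$, and so $H_w=\B(m,n)$. It suffices to show that $H_w$ has infinite index when $w\notin H$.

Let $Y$ be the Schreier graph of $H\leq G$, with base vertex $o$, and assume $o\cdot w\neq o$. Form a graph $\Gamma$ by adding two vertices $p,p'$ and setting
$$o\cdot e=p,\quad (o\cdot w)\cdot e=p',\quad p\cdot f=p,\quad p'\cdot f=o,\quad p\cdot x_i=p\ \ (i\leq m-2).$$
The generators of $H_w$ are loops at $o$.

No word interchanges two distinct vertices of $\Gamma$. Indeed, an element of odd order cannot interchange two points. So all pairs of distinct vertices of $Y$ can be oriented in a $G$-invariant way, with $o\to o\cdot w$. Orient the pairs containing $p$ away from $p$, and the remaining pairs containing $p'$ arbitrarily. Every letter preserves the orientation of each pair on which it is defined, and hence so does every word.

Now suppose that $x\cdot u^{\ell}$ is defined, with $u$ non-empty and $\ell>n/3$. If $u$ involves neither $e$ nor $f$, then $x\in Y\cup\{p\}$ and $x\cdot u^n=x$. Otherwise $u$ can be read from at most two vertices, so two of $x,\ x\cdot u,\ x\cdot u^2$ coincide. It follows that $x\cdot u^2=x$. As $u$ cannot interchange distinct vertices, $x\cdot u=x$.

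Thus $\Gamma$ has property $(C)$, and Proposition 1 gives $H_w\cap G=H$. Therefore $H_w$ has infinite index. $\square$

\bigskip

The constant $n_0$ comes from Coulon's criterion, and we have not made it explicit. Our proof says nothing about even exponents.

\medskip

{\bf Question 1.} Does the Theorem hold for all sufficiently large even $n$?

\medskip

{\bf Question 2.} Does $\B(2,n)$ have a finitely generated {\em normal} subgroup with undecidable membership problem?

\vspace{1.5cm}

{ REFERENCES:}

\bigskip

[Ad] Adian, S. \ The Burnside problem and identities in groups. \ Springer, 1979.

[Ak] Akhmedov, A. \ A new metric criterion for non-amenability I. \ arXiv preprint, 2009.

[CG] Coulon, R., Gruber, D. \ Small cancellation theory over Burnside groups. \ {\em Adv. Math.} {\bf 353} (2019).

[Co] Coulon, R. \ Detecting trivial elements of periodic quotients. \ {\em Bull. Soc. Math. France} {\bf 146} (2018).

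[CST] Cascioli, A., Shepherd, S., Tent, K. \ A new proof of nonamenability for free Burnside groups of odd exponent. \ arXiv:2611.16826.

[DS] Donoso-Echenique, M., Silva, E. \ Free Burnside groups of large odd exponent have cost 1. \ arXiv:2608.20472.

[FK] Feldkamp, C., Kionke, S. \ On upper bounds for the first $\ell^2$-Betti number. \ {\em Proc. Amer. Math. Soc.} {\bf 151} (2023).

[Hi] Higman, G. \ Subgroups of finitely presented groups. \ {\em Proc. Roy. Soc. London Ser. A} {\bf 262} (1961).

[Ho] Howson, A.G. \ On the intersection of finitely generated free groups. \ {\em J. London Math. Soc.} {\bf 29} (1954).

[Kh] Kharlampovich, O. \ The word problem for the Burnside varieties. \ {\em J. Algebra} {\bf 173} (1995).

[Lo] Lothaire, M. \ Combinatorics on words. \ Addison-Wesley, 1983.

[Mi] Mihailova, K. \ The occurrence problem for direct products of groups. \ {\em Dokl. Akad. Nauk SSSR} {\bf 119} (1958).

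[OS] Olshanskii, A., Sapir, M. \ Non-amenable finitely presented torsion-by-cyclic groups. \ {\em Publ. Math. IH\'ES} {\bf 96} (2002).

[Po] Post, E. \ Recursive unsolvability of a problem of Thue. \ {\em J. Symbolic Logic} {\bf 12} (1947).

[Ro] Rotman, J. \ An introduction to the theory of groups, 4th edition. \ Springer, 1995.

[Sh] Shirvanyan, V. \ Embedding the group $B(\infty,n)$ in the group $B(2,n)$. \ {\em Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 40} (1976).

[St] Stallings, J. \ Topology of finite graphs. \ {\em Invent. Math.} {\bf 71} (1983).

[Um] Umirbaev, U. \ The occurrence problem for free solvable groups. \ {\em Algebra and Logic} {\bf 34} (1995).

\end{document}
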